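\documentclass{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\sO{{\mathcal O}}
\newcommand\Bim{{\rm Bim}}
\newcommand\Gal{{\rm Gal}}
\newcommand\reg{{\rm reg}}

\title{The dynamical Mordell--Lang problem for compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how an orbit in a compact K\"ahler manifold meets an analytic subset. For an automorphism, or any unramified endomorphism, we show that the return times form a finite union of arithmetic progressions, up to a finite set. For algebraic varieties this is a theorem of Bell, Ghioca and Tucker. Its proof is $p$-adic and does not apply to non-algebraic manifolds. We reduce the problem to the algebraic reduction, and do so for arbitrary dominant meromorphic maps. The reduction uses the recently established K\"ahler minimal model theory and a bound for the volumes of iterated subvarieties in symplectic varieties of algebraic dimension zero.
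\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the set of times at which an orbit in a compact K\"ahler manifold meets an analytic subset. The main result is the following.

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold and $f:X\to X$ an unramified holomorphic map, for instance an automorphism. For every $x\in X$ and every closed analytic subset $V\subset X$, the set
$$\{n\ge 0 \mid f^n(x)\in V\}$$
is the union of a finite set and finitely many arithmetic progressions.
\end{theorem}

This settles, in every dimension, the unramified case of the K\"ahler version of the dynamical Mordell--Lang conjecture of [GT09]. It covers all surjective endomorphisms of non-uniruled compact K\"ahler manifolds, since these are unramified.

Call a sequence $(x_n)$ in $X$ \emph{generic} if every proper closed analytic subset contains $x_n$ for only finitely many $n$. The content of Theorem \ref{main} is that Zariski dense orbits are generic. For arbitrary maps we show that genericity can be tested with meromorphic functions.

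\begin{theorem}\label{transfer}
Let $f$ be a dominant meromorphic self-map of a compact K\"ahler manifold $X$. Suppose that the orbit $x_n=f^n(x)$ avoids the indeterminacy locus and is Zariski dense. Then it is generic if and only if the zero divisor of each non-zero meromorphic function contains $x_n$ for only finitely many $n$. If $X$ has algebraic dimension at most $1$, the orbit is always generic.
\end{theorem}

For automorphisms of affine varieties, Theorem \ref{main} is Bell's extension [Be06] of the Skolem--Mahler--Lech theorem. For \'etale endomorphisms of quasi-projective varieties it was proved in [BGT10]; later work is surveyed in [Xi23]. These proofs reduce the variety modulo a prime, so they need a field of definition. Deforming to an algebraic situation is not possible in general either, as the automorphisms of non-algebraic K3 surfaces in [Mc02] show. We know of no version of the theorem for non-algebraic manifolds in the literature.

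The main difficulty lies in the symplectic building blocks of $X$. Call a symplectic variety (see Section 2) \emph{elementary} if it has no non-constant meromorphic function and every generically finite map onto it is bimeromorphic. Such a variety may contain subvarieties, and these have not been classified. The next theorem shows that a dense orbit never meets those of positive dimension.

\begin{theorem}\label{trap}
Let $g$ be a bimeromorphic self-map of an elementary symplectic variety $S$. Suppose that $x\in S$ is singular, or lies on a proper subvariety of positive dimension. Then the total transforms of $x$ under the maps $g^n$, $n\geq 0$, all lie in one proper analytic subset of $S$.
\end{theorem}

Section 3 contains the proof. Its main point is that $g$ acts on the transcendental part of $H^2$ through the Hodge group, which fixes the volume polynomial of every subvariety. In Section 4 we deduce Theorem \ref{transfer}. Theorem \ref{main} needs one more argument, because the map induced on the algebraic reduction may be ramified.

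We rely on the existence of good minimal models for compact K\"ahler pairs, stated as Theorem \ref{mmp}. At present this result is available in preprint form.

\section{Preliminaries}

A \emph{variety} is an irreducible reduced compact complex space bimeromorphic to a compact K\"ahler manifold. Subvarieties are closed and irreducible. A \emph{cover} is a generically finite dominant meromorphic map of varieties. We write $A(X)$ for the base of the algebraic reduction and $a(X)$ for its dimension. For a torus $T$, $A(T)$ is the largest quotient which is an abelian variety.

We use two facts about a compact K\"ahler manifold. First, cycles of bounded volume lie in finitely many compact components of the Barlet space. Second, by [DP04]:
\begin{itemize}
\item[(DP)] The K\"ahler cone is a connected component of the set of real $(1,1)$-classes $\alpha$ with $\int_V\alpha^{\dim V}>0$ for all subvarieties $V$. A nef class with positive top self-intersection contains a K\"ahler current with analytic singularities.
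\end{itemize}

To move orbits between bimeromorphic models we use the following device. A \emph{place} of a variety $X$ is an ultrafilter on $X$ containing all non-empty Zariski open sets. Its limit point is its \emph{centre}. Every point is the centre of a place. Places push forward functorially under dominant meromorphic maps $\varphi$, and every place of the target is a push-forward. The pair of centres of $\xi$ and $\varphi\xi$ lies on the graph $\Gamma_\varphi$.

A sequence of places is \emph{generic} if its sequence of centres is generic. It is \emph{dense} if its centres are Zariski dense along every infinite arithmetic progression of indices.

\begin{lemma}\label{places}
A dominant meromorphic map sends generic (resp.\ dense) sequences of places to generic (resp.\ dense) sequences. For a cover the converse holds as well.
\end{lemma}

\begin{proof}
Passing to the graph, it suffices to treat holomorphic maps, and these commute with taking centres. The preimage of a proper analytic subset is a proper subset. For a generically finite map, so is the image.
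\end{proof}

\begin{lemma}\label{chow}
Let $W$ be a variety such that $W\to A(W)$ is holomorphic, and let $B$ be a projective variety. Let $V\subset W\times B$ be a subvariety dominating $W$, with general fibre of dimension $e$. Then the image of $V$ in $A(W)\times B$ has dimension at most $a(W)+e$. In particular, if $V\ne W\times B$, then $V$ does not dominate $A(W)\times B$.
\end{lemma}

\begin{proof}
The meromorphic map $w\mapsto V_w$ takes values in a Chow variety of $B$. That variety is projective, so the map factors through $A(W)$.
\end{proof}

The next lemma is a form of the almost homogeneity theorem of Fujiki and Campana [Fu83], [Ca85].

\begin{lemma}\label{horizontal}
Let $\pi:X\to Y$ be a surjective holomorphic map of varieties with irreducible general fibre and $a(X)=a(Y)$. Suppose that some line bundle on $X$ is ample on the general fibre. Then the proper subvarieties of $X$ dominating $Y$ all lie in one proper analytic subset.
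\end{lemma}

\begin{proof}
After modifications over a proper analytic subset of $Y$, we have $X\subset\PP(E)$ for a vector bundle $E$ on $Y$, say of rank $m+1$. Let $F\to Y$ be the bundle of projective frames $e:\PP(E_y)\simeq\PP^m$. It is a principal bundle under $G={\rm PGL}_{m+1}$, and is Zariski open in a projective bundle $\overline F$.

Let $\mathcal V=(V_1,\dots,V_k)$ be a finite collection of subvarieties dominating $Y$. Then
$$c(e)=\bigl(e(X_y),e(V_{1,y}),\dots,e(V_{k,y})\bigr)$$
defines a $G$-equivariant meromorphic map from $\overline F$ to a product of Chow varieties of $\PP^m$. Let $G_y$ be the stabilizer of $c(e)$, viewed as acting on $X_y$. Choose $\mathcal V$ so that the generic dimension of $G_y$ is minimal.

Let $Q$ be the image of $X\times_Y\overline F$ under $(x,e)\mapsto(c(e),e(x))$. It is a projective $G$-variety. Invariant rational functions on $Q$ give meromorphic functions on $X$. These are constant on the general fibre of $\pi$, because $a(X)=a(Y)$. By Rosenlicht's theorem they separate general orbits in $Q$. Hence $G_y$ has a dense orbit in $X_y$ for general $y$.

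The condition that the $G_y$-orbit of $x$ has dimension less than $\dim X_y$ is pulled back from an invariant constructible subset of $Q$ which is not dense. So the points satisfying it lie in a proper analytic subset $D\subset X$.

Now let $V\ne X$ be any subvariety dominating $Y$. Adding $V$ to $\mathcal V$ does not lower $\dim G_y$. Hence the identity component of $G_y$ preserves $V_y$ for general $y$, and $V\subset D$.
\end{proof}

We need two structure theorems. Here $\Q$-factorial means that every reflexive sheaf of rank one has an invertible reflexive power. Boundaries are rational.

\begin{theorem}\label{mmp}
\begin{enumerate}
\item A non-uniruled compact K\"ahler manifold has pseudo-effective canonical class.
\item Let $(X,\Delta)$ be a klt pair with $X$ a compact K\"ahler manifold and $K_X+\Delta$ pseudo-effective. There is a bimeromorphic map, extracting no divisor, to a $\Q$-factorial compact K\"ahler klt pair $(X_0,\Delta_0)$ with $K_{X_0}+\Delta_0$ nef. Here $\Delta_0$ is the transform of $\Delta$. If $\Delta=0$, then $X_0$ is terminal.
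\item If $(X_0,\Delta_0)$ is a compact K\"ahler klt pair and $K_{X_0}+\Delta_0$ is nef, then it is semiample.
\end{enumerate}
\end{theorem}

Part (1) is [Ou25]. For (2) see [HW26] and [HL26], which build on [HX26] and [OA26b]. Part (3) is [OA26b]. The projective input assumed there, logarithmic Iitaka subadditivity, holds by [OA26a] and [Ha20]. Nefness can be tested on a resolution [DHP24].

\begin{theorem}[{[BGL22, Theorems A and B]}]\label{bgl}
A compact K\"ahler klt space with numerically trivial canonical class has a projective locally trivial deformation. It also has a finite quasi-\'etale cover which is a product of a torus, irreducible Calabi--Yau varieties of dimension $\ge3$, and irreducible holomorphic symplectic varieties.
\end{theorem}

The Calabi--Yau factors are projective. On a symplectic factor of dimension $2n$ the reflexive forms are generated by the symplectic form, so $\chi(\sO)=n+1$. Factors of both kinds have irregularity zero, and their quasi-\'etale covers are of the same kind.

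Let $Y$ be a normal variety with $a(Y)=0$. It has only finitely many prime divisors [Kr75]. Let $Y^\circ$ be their complement in $Y_\reg$, and let $\Gal(Y)$ be the profinite completion of $\pi_1(Y^\circ)$. By Stein factorization and purity of the branch locus, the open subgroups of $\Gal(Y)$ classify the covers of $Y$ up to bimeromorphic equivalence. If $a(Y_1)=a(Y_2)=0$, a prime divisor of $Y_1\times Y_2$ dominating $Y_2$ is of the form $D\times Y_2$, by the same finiteness. Hence
\begin{equation}\label{gal}
\Gal(Y_1\times Y_2)=\Gal(Y_1)\times\Gal(Y_2).
\end{equation}

By a \emph{symplectic variety} we mean a $\Q$-factorial terminal compact K\"ahler space $S$ of dimension $2n>0$ with $H^1(\sO_S)=0$, whose holomorphic $2$-forms on $S_\reg$ are the multiples of a non-degenerate form $\sigma$. Put
$$H=H^2(S,\Q),\qquad N=H\cap H^{1,1},$$
and let $M\to S$ be the functorial resolution. The following facts are in [BL22].
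\begin{enumerate}
\item[(S1)] $H$ is a pure Hodge structure with $H^{2,0}=\C\sigma$. The space $H^2(M,\Q)$ is the direct sum of $H$ and the span of the exceptional divisors.
\item[(S2)] $H$ carries a rational quadratic form $q$ of signature $(3,b_2-3)$, compatible with the Hodge structure. It is positive on ${\rm Re}\,\sigma$, ${\rm Im}\,\sigma$ and K\"ahler classes. On $H^{1,1}$ it is a positive multiple of $\int\alpha^2(\sigma\bar\sigma)^{n-1}$. Moreover $\int\alpha^{2n}=c\,q(\alpha)^n$ with $c>0$.
\item[(S3)] If $S$ is not projective, then $q$ is negative semi-definite on $N$.
\item[(S4)] Locally trivial deformations of $S$ are unobstructed and have simultaneous resolutions. The period map to the quadric $\{q=0\}\subset\PP(H_\C)$ is a local isomorphism.
\end{enumerate}

Bimeromorphic maps between symplectic varieties are isomorphisms in codimension one. By (S1) and the projection formula, $\Bim(S)$ therefore acts on $H$ by Hodge isometries preserving a lattice. An element acting trivially fixes a K\"ahler class, so it is biholomorphic by the negativity lemma. Since $S$ has no vector fields, such elements form a finite group [Fu78]. Thus:
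\begin{enumerate}
\item[(S5)] The action of $\Bim(S)$ on $H$ has finite kernel. In particular $\Bim(S)$ is countable.
\end{enumerate}

Let $\mu$ be the cocharacter acting with weights $1,0,-1$ on $H^{2,0},H^{1,1},H^{0,2}$. The \emph{Hodge group} $G$ is the smallest $\Q$-subgroup of ${\rm GL}(H)$ containing the image of $\mu$. It is connected, and its invariant rational subspaces are the Hodge substructures. It fixes $q$ and every element of $N$. We let it act trivially on the exceptional classes of $M$. For a subvariety $V\subset M$, the polynomial
$$P_V(\alpha)=\int_V\alpha^{\dim V}$$
on $H^2(M,\Q)$ is rational and $\mu$-invariant. Hence \emph{$P_V$ is $G$-invariant}.

A Hodge substructure of $N^\perp$ containing $\sigma$ equals $N^\perp$, and any other one lies in $N$. So $N^\perp/(N\cap N^\perp)$ is an irreducible $G$-module over $\Q$.

\begin{lemma}\label{isotropic}
Suppose that $S$ is not projective and that $q|_N$ is degenerate. Let $\ell$ span its radical, with $q(\ell,\cdot)>0$ on K\"ahler classes. Then $\ell$ is nef, of numerical dimension $n$, and $\ell^n$ is numerically trivial on every proper subvariety of $M$.
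\end{lemma}

\begin{proof}
The group $G$ is not reductive. Otherwise $\ell^\perp$ would have an invariant complement, spanned by a class of $N$, whereas $N\subset\ell^\perp$.

Let $\mathfrak u\ne0$ be the Lie algebra of the unipotent radical, inside $\mathfrak{so}(H)=\Lambda^2H$. It kills $N$, so it lies in $\Lambda^2N^\perp$. It acts trivially on the irreducible module $N^\perp/\ell$, so it lies in $\ell\wedge N^\perp\simeq N^\perp/\ell$. By irreducibility, $\mathfrak u=\ell\wedge N^\perp$. Thus, with $\tau=\sigma+\bar\sigma$, the Lie algebra of $G(\R)$ contains
$$\alpha\mapsto q(\alpha,\ell)\tau-q(\alpha,\tau)\ell .$$

Let $\omega$ be a K\"ahler class on $M$ whose component $\omega_H$ in $H_\R$ is K\"ahler on $S$. Put $b=q(\tau)/(2q(\omega_H,\ell))>0$. The one-parameter group just found carries $\omega+bt^2\ell$ to $\omega+t\tau$, for each real $t$. Therefore
$$P_V(\omega+bt^2\ell)=P_V(\omega+t\tau).$$
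Let $k=\dim V$ and compare coefficients. The number $\int_V\ell^j\omega^{k-j}$ vanishes if $2j>k$. Otherwise it is a positive multiple of $\int_V(\sigma\bar\sigma)^j\omega^{k-2j}\geq0$. By (DP), $\omega+s\ell$ is K\"ahler for all $s\ge0$, so $\ell$ is nef. The other assertions follow by taking $j=n$ and $j=n+1$.
\end{proof}

Call a surjective holomorphic map $R\to B$ onto a projective variety \emph{tight} if no proper subvariety of $R$ dominates $B$.

\begin{lemma}\label{tight}
Suppose that $S$ is not projective and carries a non-zero divisor $D$, not necessarily effective, whose class is orthogonal to $N$. Then $S$ has a tight map onto a variety of dimension $n$. This applies in particular if $0<a(S)<\dim S$.
\end{lemma}

\begin{proof}
Write $D=D_+-D_-$ with $D_\pm$ effective and without common component. By (S2), $q(D_\pm)=q(D_+,D_-)\geq0$. By (S3), both classes lie in the radical of $N$. One of them, say $D_+$, is non-zero, so it is nef by Lemma \ref{isotropic}. Theorem \ref{mmp}(3), applied to $(S,\varepsilon D_+)$, shows that it is semiample. By Lemma \ref{isotropic} the associated map has $n$-dimensional image and is tight. For the last assertion, take the divisor of a non-constant meromorphic function.
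\end{proof}

\section{Proof of Theorem 1.3}

In this section $S$ and the $S_i$ are elementary symplectic varieties. Let $S^*$ be the set of smooth points of $S$ lying on no proper subvariety of positive dimension.

\begin{lemma}\label{simple}
\begin{enumerate}
\item A very general point of $S$ lies in $S^*$.
\item Let $V\subset S_1\times\dots\times S_r$ be a proper subvariety dominating every factor. Then for some $i\ne j$ its image in $S_j\times S_i$ is the graph of a bimeromorphic map.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose not. Since $a(S)=0$, a lemma of Fujiki (see [Ca26, Section 5]) gives a cover of $S$ which dominates a variety $B$ with $0<\dim B<\dim S$. The cover is trivial, and $a(B)=0$. By Kodaira's criterion, a K\"ahler model of $B$ has a non-zero holomorphic $2$-form. Its pull-back to $S$ is everywhere degenerate, which is impossible.

(2) Discarding factors, we may assume that $V$ dominates $P=S_1\times\dots\times S_{r-1}$. The general fibres of $V\to P$ are proper analytic subsets of $S_r$ and sweep it out. By (1) they are finite. By \eqref{gal}, $V$ is the graph of a dominant map $\varphi:P\dashrightarrow S_r$.

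Write $\varphi^*\sigma_r=\sum c_j\sigma_j$. At a general point, the kernel of this form is the kernel of $d\varphi$. So $\varphi$ factors through a cover $\prod_{c_j\ne0}S_j\dashrightarrow S_r$. This cover is bimeromorphic, and by (1) the product has only one factor.
\end{proof}

\begin{lemma}\label{purity}
Let $u:S\dashrightarrow S'$ be a bimeromorphic map of symplectic varieties and $x\in S$ a smooth point. Then $u$ is biholomorphic near $x$, unless $\Gamma_u$ contains a subvariety $W\times\{x'\}$ with $x\in W$ and $\dim W>0$. In particular $\Bim(S)$ acts on $S^*$.
\end{lemma}

\begin{proof}
Let $p_1,p_2$ be the projections of $\Gamma_u$. The fibres of $p_2$ are connected. If there is no such $W$, those meeting $p_1^{-1}(x)$ are points. Then $p_2$ embeds $p_1^{-1}(U)$ as an open subset of $S'$, for a small smooth neighbourhood $U$ of $x$. The modification $p_1^{-1}(U)\to U$ contracts no divisor, since $u$ is an isomorphism in codimension one. As $U$ is smooth, it is an isomorphism.
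\end{proof}

For smooth $S$, the next proposition follows from the hyperk\"ahler SYZ theorem [EM26], [OA26c]. We need it for singular $S$. The idea of using a projective bundle over $M\times M$, and a determinant vanishing along the diagonal, is taken from the non-vanishing argument of [OA26b].

\begin{proposition}\label{definite}
The form $q$ is negative definite on $N$.
\end{proposition}

\begin{proof}
Otherwise there is a line bundle $L$ whose class $\ell$ is as in Lemma \ref{isotropic}. Since $a(S)=0$, Lemma \ref{tight} shows that no positive power of $L$ has a non-zero meromorphic section. Put $d=\dim S$ and fix an integer $m>10$ with $m^d>12\cdot8^d(2d+1)!$.

\medskip\noindent\emph{Step 1: two K\"ahler classes.}
By (S2) we can scale a K\"ahler class $\omega$ on $S$ so that $(\omega/s+s\ell)^d\to3/2$ as $s\to\infty$. Fix a large integer $s>m^{2d+1}$. Since $K_M$ is exceptional over $S$, a small perturbation of $\omega/s+s\ell$ is a class $\alpha$ on $M$ such that
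\begin{equation}\label{open}
\alpha,\ \alpha-s\ell\ \text{ are K\"ahler},\qquad 1<\alpha^d<2,\qquad K_M\cdot\alpha^{d-1}<\frac1{2m}.
\end{equation}
Subscripts $1,2$ denote pull-backs from the factors of $M\times M$. Let
$$Z=\PP(L_1\oplus L_2)\to M\times M$$
be the bundle of rank one quotients. Its tautological class $\zeta$ is nef, and $\Theta=\alpha_1+\alpha_2+s\zeta$ is K\"ahler.

Choose $x,y\in S^*$ in different orbits of the countable group $\Bim(S)$. Choose $z\in Z$ over $(x,y)$, outside the two obvious sections. Let $V\ni z$ be a subvariety of positive dimension. By Lemmas \ref{simple} and \ref{purity}, its image $V'$ is one of
$$\{(x,y)\},\qquad M\times\{y\},\qquad \{x\}\times M,\qquad M\times M.$$
Moreover $V$ is the full preimage of $V'$. Otherwise it would be a multisection, and the norm of the fibre coordinate would be a non-zero meromorphic section of a positive power of $L_1\otimes L_2^{-1}$ on $V'$. This was excluded above.

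So $V$ is smooth and $\Theta^{\dim V}\cdot V\ge s>m^{\dim V}$. Apply (DP) to the classes $\Theta-tE_z$, $0<t\le m$, on the blow-up of $Z$ at $z$, and likewise to $\alpha-tE_x$, $0<t\le1$, on the blow-up of $M$ at $x$. We obtain that
\begin{equation}\label{seshadri}
\Theta-mE_z\quad\text{and}\quad\alpha-E_x\quad\text{are K\"ahler.}
\end{equation}

\medskip\noindent\emph{Step 2: a projective deformation.}
Approximate $\alpha$ by a rational class, with component $v$ in $H$. There is a period point close to $[\sigma]$ and orthogonal to $\ell$ and $v$. By (S4) it gives a small deformation of $(M,L)$ on which the rational class has type $(1,1)$. Conditions \eqref{open} and \eqref{seshadri} are open.

We may therefore assume that they hold with $M$ projective and not uniruled, and with $\alpha$ rational. Nothing else about $M$ will be used. The second condition in \eqref{seshadri} now holds for general $x$. Intersecting with $(\alpha-E_x)^{d-1}$ gives, for every effective divisor $D$,
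\begin{equation}\label{mult}
{\rm mult}_xD\le D\cdot\alpha^{d-1}.
\end{equation}

\medskip\noindent\emph{Step 3: a Wronskian.}
For large divisible $k$, by \eqref{seshadri}, the sections of $k\Theta$ separate jets of order $<mk$ at $z$. The space of these jets has dimension
$$r\ge(mk)^{2d+1}/(2d+1)!.$$
Choose an $r$-dimensional space $W$ of sections mapping isomorphically onto it. The determinant of the map from $W\otimes\sO_Z$ to the jet bundle is a non-zero section
$$w\in H^0(Z,\,rk\Theta+r'K_Z),\qquad 0\le r'\le rmk.$$

Over the diagonal $\Delta$ we have $Z|_\Delta=\Delta\times\PP^1$. Let $I$ be the ideal of $\Delta\times\{t\}\simeq M$, for any $t\in\PP^1$. We claim that for large $k$
\begin{equation}\label{half}
h^0\bigl(k\Theta\otimes\sO_Z/I^{2mk}\bigr)\le r/2 .
\end{equation}
The graded pieces of this sheaf are the bundles $F_i={\rm Sym}^i(I/I^2)\otimes\sO(k(2\alpha+s\ell))$ for $i<2mk$. The bundle $I/I^2$ is an extension of $\sO_M$ by $\Omega^1_M$.

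Fix $b$ large and divisible. Let $C$ be a general complete intersection of $d-1$ divisors of class $b\alpha$. By [Mi87], $\Omega^1_M|_C$ is nef, so its maximal slope is at most $K_M\cdot C$. By \eqref{open}, the maximal slope of $F_i|_C$ is then at most $4k\,\alpha\cdot C$.

Filter $H^0(M,F_i)$ by the order of vanishing along $C$. The conormal bundle of $C$ is $\sO_C(-b\alpha)^{\oplus(d-1)}$, so only orders $\le4k/b$ contribute. Hence, for large $k$,
$$\frac{h^0(M,F_i)}{{\rm rk}\,F_i}\le\binom{\lfloor4k/b\rfloor+d-1}{d-1}\bigl(4kb^{d-1}\alpha^d+1\bigr)\le3(4k)^d .$$
The ranks of the $F_i$ add up to at most $(2mk)^{d+1}$. Now \eqref{half} follows from the choice of $m$.

By \eqref{half}, at least $r/2$ members of a suitable basis of $W$ lie in $I^{2mk}$. Their derivatives of order $<mk$ lie in $I^{mk}$. So $w$ vanishes to order at least $rmk/2$ along $\Delta\times\{t\}$. Since $t$ is arbitrary, it does so along $Z|_\Delta$.

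We have $K_Z=-2\zeta+\ell_1+\ell_2+K_{M\times M}$. Expand $w$ in the homogeneous fibre coordinates and take a non-zero coefficient. It vanishes to order at least $rmk/2$ along $\Delta$. Restricting it to a general slice $M\times\{x\}$, we obtain an effective divisor
$$D\equiv rk\alpha+r'K_M+j\ell,\qquad 0\le j\le rks,\qquad {\rm mult}_xD\ge rmk/2 .$$
By \eqref{open}, $D\cdot\alpha^{d-1}\le5rk$. As $m>10$, this contradicts \eqref{mult}.
\end{proof}

Thus $H=N^\perp\oplus N$, and $N^\perp$ is irreducible. Define a character $\lambda$ of $\Bim(S)$ by $u^*\sigma=\lambda(u)\sigma$. For hyperk\"ahler manifolds, the following goes back to [Og08].

\begin{corollary}\label{commute}
The kernel of $\lambda$ is finite. For $g,w\in\Bim(S)$, some positive power of $g$ commutes with $w$.
\end{corollary}

\begin{proof}
The kernel acts trivially on $N^\perp$ and through a finite group on $N$. So it is finite by (S5). All conjugates $g^jwg^{-j}$ lie in the finite set $w\ker\lambda$.
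\end{proof}

The computation of the Hodge group in the next proof follows Zarhin's method [Za83], although $N^\perp$ is not polarized.

\begin{proposition}\label{theta}
Let $g\in\Bim(S)$ have infinite order. There is a nef class $\theta\in N^\perp_\R$ with $\theta^{\dim S}>0$ such that
$$P_V\bigl((g^j)^*\theta\bigr)=P_V(\theta)$$
for all $j\in\Z$ and all subvarieties $V$.
\end{proposition}

\begin{proof}
The Hodge endomorphisms of $N^\perp$ form a number field $K$, with an embedding $\iota:K\to\C$ given by the action on $\sigma$. The $q$-adjoint is an involution $*$ of $K$, and $\iota\circ *=\bar\iota$. Let $\gamma\in K$ be the restriction of $g^*$. Then $\gamma\gamma^*=1$, and $\gamma$ is not a root of unity by Corollary \ref{commute}. So $*$ is non-trivial, and the equation $uu^*=1$ defines a $\Q$-torus $U\subset{\rm Res}_{K/\Q}\mathbb G_m$.

We claim that $U\subset G$. The cocharacter group of ${\rm Res}_{K/\Q}\mathbb G_m$ has a basis $e_\tau$ indexed by the embeddings $\tau$ of $K$, and
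$${\det}_K\circ\mu=e_\iota-e_{\iota\circ*}.$$
The Galois conjugates $e_\tau-e_{\tau\circ*}$ of this cocharacter generate $U$. Hence $\det_K(G)\supset U$. The group $G$ acts faithfully and irreducibly on $N^\perp$, so it is reductive. Its connected centre therefore maps onto $\det_K(G)$. This centre is contained in $U$, so for dimension reasons it equals $U$.

Thus $\gamma$, extended by the identity on $N$ and on the exceptional classes, fixes every $P_V$. The group $U(\R)$ preserves $H^{1,1}(M,\R)$. By (DP) its identity component, which contains $\gamma^2$, preserves the K\"ahler cone of $M$.

By Kronecker's theorem, $\gamma$ has an eigenvalue off the unit circle. So $\gamma^2$ is a hyperbolic isometry of the Lorentzian space $N^\perp_\R\cap H^{1,1}$. It has simple eigenvalues $\rho>1$ and $\rho^{-1}$ with isotropic eigenlines, and the orthogonal complement of these lines is negative definite.

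Let $\omega$ be a K\"ahler class on $S$, with components $\theta_\pm$ on the two lines. Since $q(\omega)>0$, we have $q(\theta_+,\theta_-)>0$. The classes $\theta_\pm=\lim\rho^{-j}\gamma^{\pm2j}\omega$ are nef. Put $\theta=\theta_++\theta_-$. Its top self-intersection is positive by (S2), and $(g^j)^*\theta=\gamma^j\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trap}]
The case of finite order is clear. Otherwise take $\theta$ as above and put $\deg V=\int_V\theta^{\dim V}$ for subvarieties $V\subset S$. We first show:
\begin{itemize}
\item[($*$)] For each $c\geq 0$, the proper subvarieties of positive dimension and degree $\le c$ lie in one proper analytic subset of $S$.
\end{itemize}
By (DP) there is a K\"ahler class $\omega$ on $M$ such that $\theta-\omega$ contains a positive current which is smooth outside a proper analytic set $\Sigma$. We include the exceptional locus in $\Sigma$. For $V\subset M$ of dimension $k$ and not contained in $\Sigma$, nefness gives
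$$\int_V(\theta^k-\omega^k)=\int_V(\theta-\omega)\sum_i\theta^i\omega^{k-1-i}\ge0 .$$
So the subvarieties of degree $\le c$ not contained in $\Sigma$ belong to finitely many compact families. By Lemma \ref{simple}(1), none of these families covers $M$. This proves ($*$).

Let $u=g^j$ with $j\in\Z$, and let $p_1,p_2$ be the projections of a resolution of $\Gamma_u$. The morphism of Hodge structures $p_2^*-p_1^*u^*$ kills $\sigma$, so it vanishes on $N^\perp$. Thus $p_2^*\theta=p_1^*u^*\theta$. With Proposition \ref{theta}, this has two consequences.
\begin{itemize}
\item If $W\times\{x'\}\subset\Gamma_u$ and $\dim W>0$, then $\deg W=0$.
\item If $u$ is biholomorphic at a point of $V$, the strict transform $u(V)$ has the same degree as $V$.
\end{itemize}

Let $S^+$ be the set of smooth points lying on no positive-dimensional subvariety of degree $0$. By Lemma \ref{purity}, every $g^j$ is biholomorphic at the points of $S^+$ and maps $S^+$ to itself. If $x\notin S^+$, applying this to negative $j$ shows that no total transform of $x$ meets $S^+$. If $x\in S^+$, then $x$ lies on a proper subvariety $V$ of positive dimension, and $g^j(x)$ lies on $g^j(V)$, which has the same degree. In both cases ($*$) finishes the proof.
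\end{proof}

\section{Proof of the Main Result}

We first describe the subvarieties of certain products. If $R\to B$ is tight, then the only subvariety of $W\times R$ dominating $W\times B$ is $W\times R$, as one sees on the general fibre over $W$. In particular, products of tight maps are tight.

\begin{lemma}\label{fibres}
Let $T$ be a torus, $R\to B$ a tight map, and $Y$ a variety with $a(Y)=0$. Let $V\subset T\times R\times Y$ be a proper subvariety dominating both $A(T)\times B$ and $Y$. Let $V'$ be its image in $T\times Y$. Then for general $y\in Y$, the fibre $V'_y$ is a proper subset of $T$ dominating $A(T)$.
\end{lemma}

\begin{proof}
By tightness, the image of $V$ in $T\times Y\times B$ is a proper subvariety. Since $A(T\times Y)=A(T)$, Lemma \ref{chow} gives $V'\ne T\times Y$. The image of $V'$ in $Y\times A(T)$ dominates both factors. By the same lemma it is all of $Y\times A(T)$.
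\end{proof}

Call a variety $Z=T\times R\times S_1\times\dots\times S_r$ \emph{split} if $T$ is a torus, the $S_i$ are elementary symplectic varieties, and $R$ has irregularity zero and a tight map $R\to B$.

\begin{proposition}\label{list}
A proper subvariety $V$ of a split variety has one of the following properties.
\begin{enumerate}
\item[(a)] It does not dominate $A(T)\times B$.
\item[(b)] Its image in $T$ lies in a translate of a proper subtorus.
\item[(c)] It does not dominate some $S_i$.
\item[(d)] Its image in some $S_j\times S_i$, $i\neq j$, is the graph of a bimeromorphic map.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that (a), (c) and (d) fail. By Lemma \ref{simple}, $V$ dominates $Y=\prod S_i$, so Lemma \ref{fibres} applies. The general $V'_y$ is irreducible, because $Y$ has no non-trivial cover.

By Ueno's theorem [Ue75, \S10], $V'_y$ is the preimage of a subvariety of a quotient torus $T/C$ which lies in a translate of an abelian subvariety. That abelian subvariety is not all of $T/C$, since $V'_y\ne T$ dominates $A(T)$. So $V'_y$ lies in a translate of a proper subtorus $T'$. There are only countably many subtori, so one $T'$ works for all general $y$. The resulting map $Y\dashrightarrow T/T'$ is constant, since $Y$ has irregularity zero. This gives (b).
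\end{proof}

The lifting argument in the next proof is modelled on the projective one in [NZ09].

\begin{proposition}\label{lift}
A dominant meromorphic self-map $f$ of a compact K\"ahler manifold of Kodaira dimension zero lifts to a split cover.
\end{proposition}

\begin{proof}
\emph{Step 1.} We show that a compact K\"ahler manifold $Y$ with $a(Y)=\kappa(Y)=0$ has a cover $T_1\times\prod S_i$, with $T_1$ a torus and the $S_i$ elementary.

Let $E$ be the sum of all prime divisors of $Y$. Apply Theorem \ref{mmp} to $(Y,\varepsilon E)$. On the minimal model, $K_{Y_0}+\varepsilon E_0$ is torsion because $a(Y)=0$. A multiple of $K_{Y_0}$ is effective, so $E_0=0$. Thus $Y_0$ has no divisors. By Theorem \ref{bgl}, it is covered by a product of a torus and irreducible holomorphic symplectic varieties, all without divisors.

Each symplectic factor is a locally trivial deformation of a projective klt variety. It is therefore homeomorphic to that variety, compatibly with the regular loci. By [GKP16, Theorem 1.5] it has a quasi-\'etale cover $Y'$ with $\hat\pi_1(Y'_\reg)=\hat\pi_1(Y')$. All connected finite \'etale covers of $Y'$ have the same non-zero $\chi(\sO)$, so they are trivial. Hence $\Gal(Y')=1$, and a minimal model of a resolution of $Y'$ is an elementary symplectic variety.

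\medskip\noindent\emph{Step 2.}
By Theorem \ref{mmp} we may regard $f$ as a self-map of a terminal model $Z$ with torsion canonical class. Theorem \ref{bgl} gives a quasi-\'etale cover $W=T\times R\times Y$. Here $T$ is the torus, $Y$ is the product of the symplectic factors of algebraic dimension zero, and $R$ is the product of the remaining factors. We replace the symplectic factors by $\Q$-factorial minimal models, which changes nothing in codimension one. Each factor of $R$ is projective or is covered by Lemma \ref{tight}. So there is a tight map $R\to B$.

Call a prime divisor \emph{horizontal} if every non-zero meromorphic function has order zero along it. A valuation which is trivial on a field is trivial on its algebraic extensions. So if a cover maps one prime divisor onto another, either both are horizontal or neither is.

A horizontal divisor of $W$ dominates $A(T)\times B$. No divisor of $T$ dominates $A(T)$, so by Lemma \ref{fibres} it does not dominate $Y$. Thus the horizontal divisors of $W$ are exactly the pull-backs of the finitely many prime divisors of $Y$. Let $U$ be the complement in $Z_\reg$ of the horizontal divisors of $Z$.

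The map $f$ contracts no divisor. Indeed, a generator $\eta$ of a trivial multiple of $K_Z$ vanishes along every exceptional divisor over $Z$. So $f^*\eta$, which is a non-zero multiple of $\eta$, would vanish along a contracted divisor. It follows that $f$ maps $U$ holomorphically to $U$, outside an analytic subset of codimension at least two. Hence it induces an endomorphism $f_*$ of $\hat\pi_1(U)$, defined up to conjugation.

\medskip\noindent\emph{Step 3.}
The group $\hat\pi_1(U)$ has the open subgroup $\hat\pi_1(T)\times\hat\pi_1(R_\reg)\times\Gal(Y)$. By Step 1 and \eqref{gal}, this contains an open subgroup
$$\Lambda\times\Phi,\qquad \Lambda=\hat\pi_1(T\times T_1),\qquad\Phi=\hat\pi_1(R_\reg).$$
Quasi-\'etale covers of $R$ have irregularity zero. So open subgroups of $\Phi$ have finite abelianization, and products of open subgroups of $\Lambda$ and $\Phi$ correspond to split covers of $Z$.

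Since $\pi_1(U)$ is finitely generated, the intersection $\Pi$ of all open subgroups of index at most $k$ is open. It is preserved by every continuous endomorphism, and it lies in $\Lambda\times\Phi$ for large $k$. Its image $\Lambda'$ in $\Lambda$ is its maximal torsion-free abelian quotient.

Choose $m$ with $m\Lambda\subset\Pi$. The preimage of $m\Lambda'$ in $\Pi$ is $m\Lambda'\times(\Pi\cap\Phi)$, and it is preserved by $f_*$. So $f$ lifts to the corresponding split cover over a Zariski open set. The lift is meromorphic, since the closure of its graph is a component of the preimage of $\Gamma_f$.
\end{proof}

Both Theorem \ref{main} and Theorem \ref{transfer} will follow from the next statement.

\begin{theorem}\label{general}
Let $f$ be a dominant meromorphic self-map of a variety $X$, and let $\xi$ be a place. If the sequence $(f^n\xi)$ is dense and its image in $A(X)$ is generic, then it is generic.
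\end{theorem}

\begin{proof}
By Lemma \ref{places}, the hypotheses pass to equivariant quotients of $X$, and we may replace $X$ by any cover to which $f$ lifts. We may also replace $(f,\xi)$ by the pairs $(f^k,f^i\xi)$, $0\le i<k$. Write $x_n$ for the centre of $f^n\xi$.

\medskip\noindent\emph{The non-uniruled case.}
By Theorem \ref{mmp}, $\kappa(X)\ge0$. A dominant meromorphic self-map of a compact K\"ahler manifold acts with finite order on the base of the Iitaka fibration [NZ09, Theorem A]. So density forces $\kappa(X)=0$. By Proposition \ref{lift} we may assume that $X=T\times R\times\prod S_i$ is split.

Since $T$ is the Albanese torus of $X$, the map $f$ descends to an affine map of $T$. Apply Proposition \ref{list} to the graph of ${\rm pr}_i\circ f$ in the split variety $X\times S_i$. Only (d) can occur, and it must involve the last factor. Hence ${\rm pr}_i\circ f$ is a projection to some $S_j$ followed by a bimeromorphic map. As $f$ is dominant, this permutes the indices. After passing to an iterate, $f$ descends to some $f_i\in\Bim(S_i)$ for each $i$.

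By density and Theorem \ref{trap}, the projections of the $x_n$ to $S_i$ form an $f_i$-orbit in $S_i^*$. They are pairwise distinct, again by density.

Suppose that a proper subvariety $V$ contains $x_n$ for infinitely many $n$. We go through the cases of Proposition \ref{list}. Case (a) contradicts the hypothesis on $A(X)$. Case (c) contradicts the preceding paragraph.

In case (b), let $t+T'$ be the translate. We argue as in [GT07]. The images of ${\rm pr}_T(x_n)-t$ in $T/T'$ satisfy a monic linear recurrence over $\Z$, so they lie in a finitely generated abelian group. Infinitely many of them vanish. By the Skolem--Mahler--Lech theorem they vanish along an infinite progression. This contradicts density.

In case (d), let $u:S_j\dashrightarrow S_i$ be the bimeromorphic map. Put $g=f_j$ and $h=u^{-1}f_iu$. Take two return times $n<n+k$, and let $y\in S_j^*$ be the projection of $x_n$. Then $w=h^{-k}g^k$ fixes $y$. If $w$ is the identity, all $x_{n+km}$ project into $\Gamma_u$. If not, choose $e>0$ such that $g^e$ commutes with $w$ (Corollary \ref{commute}). Then all $g^{em}(y)$ lie in the fixed locus of $w$, which is not Zariski dense. Both alternatives contradict density.

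\medskip\noindent\emph{The general case.}
Choose smooth K\"ahler models on which the rational quotient $\pi:X\to Y$ and the maps $X\to A(X)\to A(Y)$ and $Y\to A(Y)$ are holomorphic. The map $f$ descends to $Y$, which is not uniruled. So the image of our sequence in $Y$ is generic.

There is a line bundle on $X$ which is ample on the general fibre of $\pi$; we recall the argument, cf.\ [CH24]. Let $k$ be the fibre dimension and $\alpha$ a rational class close to a K\"ahler class. Since the general fibre is rationally connected, $\alpha^{2,0}=\pi^*\tau$ for some $\tau$. The rational class
$$\beta=\frac{\pi_*(\alpha^{k+1})}{(k+1)\,\pi_*(\alpha^k)}$$
has $(2,0)$-part $\tau$. So $\alpha-\pi^*\beta$ is rational of type $(1,1)$, and it is ample on the general fibre.

Let $Y'$ be the image of $X$ in $Y\times A(X)$. Its general fibre over $Y$ has dimension at most $a(X)-a(Y)$. By Lemma \ref{chow}, a subvariety of $X$ dominating both $Y$ and $A(X)$ therefore dominates $Y'$. Apply Lemma \ref{horizontal} to the Stein factorization of $X\to Y'$. It shows that the proper subvarieties dominating both $Y$ and $A(X)$ lie in finitely many maximal ones. Let $D$ be their union.

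A subvariety which fails to dominate $Y$ or $A(X)$ contains $x_n$ for only finitely many $n$. It remains to show the same for $D$. The total transform $p_2(p_1^{-1}D)$ of $D$ under $\Gamma_f$ has dimension less than $\dim X$. Each of its components either lies in $D$ or contains only finitely many terms of the sequence. So for large $n$, $x_n\in D$ implies $x_{n+1}\in D$. By density, $x_n\notin D$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Choose a place $\xi$ with centre $x$. Then $f^n\xi$ has centre $x_n$. For each $k$, some residue class modulo $k$ gives a Zariski dense subsequence. Since $f$ is dominant, all classes do. So $(f^n\xi)$ is dense.

Assume the condition on zero divisors, and take $A(X)$ projective. Let $X'\to X$ be a smooth modification on which the algebraic reduction is holomorphic. A proper closed subset of $A(X)$ lies in a very ample divisor $\{s_0=0\}$. Put $\varphi=s_0/s_1$ with $s_1$ general. Then $1/\varphi$ is holomorphic at no point of $X'$ over $\{s_0=0\}$. So if the centre of $f^n\xi$ in $A(X)$ lies in this divisor, $x_n$ lies in the zero divisor of $\varphi$ on $X$. Hence the image sequence in $A(X)$ is generic, and Theorem \ref{general} applies. The converse is clear.

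If $a(X)\le1$, take $A(X)$ to be a point or a smooth curve. The induced map is holomorphic, and its dense orbits are generic.
\end{proof}

For Theorem \ref{main} we need a model of $A(X)$ on which the induced map is holomorphic and has controlled ramification.

\begin{construction}\label{model}
Let $f$ be an unramified self-map of a connected compact K\"ahler manifold $X$. The general fibres of the algebraic reduction define a compact irreducible family of cycles in $X$. Let $A$ be the normalization of its image in the Barlet space, and let $F_a$ be the cycle of $a\in A$. Then $A$ is a Moishezon model of $A(X)$.

Let $g$ be the induced meromorphic self-map of $A$. There is an integer $e>0$ such that $f_*F_a=eF_{g(a)}$ for general $a$. The left side is holomorphic in $a$, and the map $b\mapsto eF_b$ is finite. As $A$ is normal, $g$ is holomorphic. It is finite, because only finitely many cycles of a given volume are supported on $f^{-1}(|F_b|)$.

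For general $b$ we have $f^*F_b=\sum_{g(a)=b}F_a$. Let $\deg_ag$ denote the local degree. By continuity,
$$f^*F_b=\sum_{g(a)=b}(\deg_ag)\,F_a\qquad\text{for all }b\in A.$$
Let $m(a)$ be the largest multiplicity of a component of $F_a$. Since $f$ is unramified, the formula gives
$$m(g(a))\ge(\deg_ag)\,m(a).$$

The sets $A_j=\{m\ge j\}$ are analytic. Indeed, they are defined by the existence of a decomposition $F_a=jC+C'$ with $C\neq0$, where $C$ and $C'$ range over finitely many compact families. They are empty for large $j$. Where $\deg_ag=1$, the map $g$ is a local isomorphism, by normality. So its ramification locus ${\rm Ram}(g)$ satisfies
\begin{equation}\label{strata}
g(A_j)\subset A_j,\qquad g\bigl(A_j\cap{\rm Ram}(g)\bigr)\subset A_{j+1}.
\end{equation}
\end{construction}

\begin{lemma}\label{padic}
For $a\in A$ and a closed analytic set $V\subset A$, the set $\{n\mid g^n(a)\in V\}$ is the union of a finite set and finitely many arithmetic progressions.
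\end{lemma}

\begin{proof}
We follow [BGT10], with \eqref{strata} in place of \'etaleness. By [Ar70], $A$ is a proper algebraic space, and $g$, $V$ and the $A_j$ are algebraic. Spread out these data, the point $a$ and the inclusions \eqref{strata} over a finitely generated subring of $\C$. Embed that ring in $\Z_p$ for a suitable odd prime $p$, as in [Be06].

The reduction of $a$ modulo $p$ is preperiodic. The largest $j$ such that a point lies in $A_j$ cannot decrease along the orbit, so it is constant on the periodic cycle. By \eqref{strata}, $g$ is unramified along the cycle. After splitting the orbit into progressions, we may thus assume that $g$ fixes the reduction $\bar a$ and is unramified there.

Write the complete local ring at $\bar a$ as a quotient of $\Z_p[[t_1,\dots,t_k]]$, with $k$ minimal and with $a$ given by $t=0$. Lift $g$ to a tuple $h$ of power series. Then $h(0)\equiv0$ modulo $p$, and the linear part of $h$ is invertible modulo $p$. So $h(pt)/p$ is a tuple of restricted power series which reduces to an affine automorphism modulo $p$. Some iterate of it is congruent to the identity.

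By [Po14], the orbits of this iterate are restrictions of analytic maps on $\Z_p$. By Strassman's theorem, a local equation of $V$ vanishes along such an orbit either identically or finitely often.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may discard finitely many terms of the orbit and split it into finitely many progressions. By Noetherian induction we may thus assume that its Zariski closure $Z$ is irreducible, that $f(Z)=Z$, and that every infinite progression is dense in $Z$. It suffices to show that the orbit is generic in $Z$.

Since $Z$ is a component of $f^{-1}(Z)$, the map $f$ induces an \'etale self-map of the normalization of $Z$, and hence of its functorial resolution. Replace $X$ by this resolution, which is a compact K\"ahler manifold. Choose a place $\xi$ whose centre lies over $x$. By Lemma \ref{places}, the sequence $(f^n\xi)$ is dense.

Its centres in the model $A$ of Construction \ref{model} form a $g$-orbit which is dense along every progression. By Lemma \ref{padic} this orbit is generic. By Theorem \ref{general}, so is $(f^n\xi)$.
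\end{proof}

\begin{thebibliography}{DHP24}

\bibitem[Ar70]{Ar70} M. Artin, Algebraization of formal moduli II, Ann. of Math. 91 (1970).

\bibitem[BGL22]{BGL22} B. Bakker, H. Guenancia, C. Lehn, Algebraic approximation and the decomposition theorem for K\"ahler Calabi--Yau varieties, Invent. Math. 228 (2022).

\bibitem[BL22]{BL22} B. Bakker, C. Lehn, The global moduli theory of symplectic varieties, J. Reine Angew. Math. 790 (2022).

\bibitem[Be06]{Be06} J. Bell, A generalised Skolem--Mahler--Lech theorem for affine varieties, J. London Math. Soc. 73 (2006).

\bibitem[BGT10]{BGT10} J. Bell, D. Ghioca, T. Tucker, The dynamical Mordell--Lang problem for \'etale maps, Amer. J. Math. 132 (2010).

\bibitem[Ca85]{Ca85} F. Campana, R\'eduction d'Alban\`ese d'un morphisme propre et faiblement k\"ahl\'erien I, II, Compositio Math. 54 (1985).

\bibitem[Ca26]{Ca26} F. Campana, Bogomolov decomposition and compact K\"ahler manifolds of algebraic dimension zero, arXiv:2605.19713.

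\bibitem[CH24]{CH24} B. Claudon, A. H\"oring, Projectivity criteria for K\"ahler morphisms, preprint (2024).

\bibitem[DHP24]{DHP24} O. Das, C. Hacon, M. P\u aun, On the 4-dimensional minimal model program for K\"ahler varieties, Adv. Math. 443 (2024).

\bibitem[DP04]{DP04} J.-P. Demailly, M. P\u aun, Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold, Ann. of Math. 159 (2004).

\bibitem[EM26]{EM26} P. Engel, M. Mauri, Hyperk\"ahler SYZ conjecture, arXiv:2610.12277.

\bibitem[Fu78]{Fu78} A. Fujiki, On automorphism groups of compact K\"ahler manifolds, Invent. Math. 44 (1978).

\bibitem[Fu83]{Fu83} A. Fujiki, On the structure of compact complex manifolds in $\mathcal C$, Adv. Stud. Pure Math. 1 (1983).

\bibitem[GT07]{GT07} D. Ghioca, T. Tucker, Mordell--Lang and Skolem--Mahler--Lech theorems for endomorphisms of semiabelian varieties, arXiv:0710.1669.

\bibitem[GT09]{GT09} D. Ghioca, T. Tucker, Periodic points, linearizing maps, and the dynamical Mordell--Lang problem, J. Number Theory 129 (2009).

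\bibitem[GKP16]{GKP16} D. Greb, S. Kebekus, T. Peternell, \'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties, Duke Math. J. 165 (2016).

\bibitem[HW26]{HW26} C. Hacon, P. Wang, Termination of the K\"ahler MMP with scaling, arXiv:2611.29683.

\bibitem[HX26]{HX26} C. Hacon, L. Xie, On the K\"ahler MMP and the transcendental base-point-free theorem, arXiv:2607.24986.

\bibitem[Ha20]{Ha20} K. Hashizume, Log Iitaka conjecture for abundant log canonical fibrations, Proc. Japan Acad. Ser. A 96 (2020).

\bibitem[HL26]{HL26} Z. Hu, K. Liu, Good minimal models and termination with scaling for compact K\"ahler pairs, arXiv:2611.41013.

\bibitem[Kr75]{Kr75} V. Krasnov, Compact complex manifolds without meromorphic functions, Mat. Zametki 17 (1975).

\bibitem[Mc02]{Mc02} C. McMullen, Dynamics on K3 surfaces: Salem numbers and Siegel disks, J. Reine Angew. Math. 545 (2002).

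\bibitem[Mi87]{Mi87} Y. Miyaoka, Deformations of a morphism along a foliation and applications, Proc. Sympos. Pure Math. 46 (1987).

\bibitem[NZ09]{NZ09} N. Nakayama, D.-Q. Zhang, Building blocks of \'etale endomorphisms of complex projective manifolds, Proc. London Math. Soc. 99 (2009).

\bibitem[Og08]{Og08} K. Oguiso, Bimeromorphic automorphism groups of non-projective hyperk\"ahler manifolds, J. Differential Geom. 78 (2008).

\bibitem[OA26a]{OA26a} OpenAI, Log abundance in characteristic zero, preprint, 24 September 2026, github.com/openai/math.

\bibitem[OA26b]{OA26b} OpenAI, Log abundance for compact K\"ahler spaces under logarithmic Iitaka subadditivity, preprint, October 2026, github.com/openai/math.

\bibitem[OA26c]{OA26c} OpenAI, The strong hyperk\"ahler SYZ conjecture, preprint, 23 September 2026, github.com/openai/math.

\bibitem[Ou25]{Ou25} W. Ou, A characterization of uniruled compact K\"ahler manifolds, arXiv:2501.18088.

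\bibitem[Po14]{Po14} B. Poonen, $p$-adic interpolation of iterates, Bull. London Math. Soc. 46 (2014).

\bibitem[Ue75]{Ue75} K. Ueno, Classification theory of algebraic varieties and compact complex spaces, Lecture Notes in Math. 439, Springer (1975).

\bibitem[Xi23]{Xi23} J. Xie, Around the dynamical Mordell--Lang conjecture, arXiv:2307.05885.

\bibitem[Za83]{Za83} Yu. Zarhin, Hodge groups of K3 surfaces, J. Reine Angew. Math. 341 (1983).

\end{thebibliography}
\end{document}
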